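# Random-field-induced order in the XY model: all dimensions and the sharp temperature scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbour XY model on $\mathbb Z^d$ in an i.i.d. centred subgaussian field of small strength $\varepsilon$ along $e_2$. For every $d\ge2$ we prove that it has magnetization close to $\pm e_1$. For $d\ge3$ this holds at all inverse temperatures $\beta\ge\beta_0$, with $\beta_0$ independent of $\varepsilon$. For $d=2$ it holds for $\beta\ge\beta_0\log(1/\varepsilon)$. Both conditions are optimal for this conclusion, up to the constant.

## 1. Introduction

Write spins as $\sigma_x=(c_x,s_x)=(\cos\theta_x,\sin\theta_x)$. Let $h_x=\varepsilon\alpha_x$, where the $\alpha_x$ are i.i.d. and subgaussian, with mean $0$ and variance $1$. On $\Lambda_N=[-N,N]^d\cap\mathbb Z^d$, with $\sigma\equiv e_1$ outside, let
$$\mu_N(d\sigma)\propto\exp\Big(\beta\sum_{\langle xy\rangle}\sigma_x\cdot\sigma_y+\beta\sum_xh_xs_x\Big)\prod_xd\theta_x .$$
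We write $\mathbb P,\mathbb E$ for the disorder and $\bar f_A$ for the average of $f$ over $A$.

**Previous results.** Crawford [1] proved that block magnetizations are close to a vector along $e_1$ in a Kac version of this model. There $\alpha_x=\pm1$, the interaction range diverges as $\varepsilon\to0$, and $\beta>\beta_0(\varepsilon)$. He left the nearest-neighbour model open. The best results I know for it are proved for Gaussian fields:

- Crawford [2] treats $d=3$, with threshold $\beta_0(\varepsilon)\lesssim\varepsilon^{-2}\,\mathrm{poly}|\log\varepsilon|$.
- Crawford and Ruszel [3] treat $d=2$, with threshold $\varepsilon^{-2}|\log\varepsilon|^{-1+o(1)}$. They note that they have no proof for $d\ge4$.

**New results.** Let $\Delta$ be the graph Laplacian of $\mathbb Z^d$, and put
$$G=(-\Delta)^{-1}(0,0)\quad(d\ge3),\qquad G=\tfrac1{2\pi}\log(1/\varepsilon)\quad(d=2).$$
A *block* is a cube $z+[0,L)^d$ with $z\in L\mathbb Z^d$. It is *inner* if its distance from $\Lambda_N^c$ is at least $2L^2$.

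**Theorem 1.** Let $d\ge2$ and $\xi\in(0,1)$. There are $\varepsilon_0,\beta_0>0$, depending only on $d$, $\xi$ and the law of $\alpha_0$, such that the following hold whenever
$$0<\varepsilon\le\varepsilon_0,\qquad\beta\ge\beta_0G .$$

(a) There are $L\asymp(\varepsilon\sqrt G)^{-1}$ and $N_0$ such that $\mathbb E\,\mu_N(\bar c_b)\ge1-\xi$ for all $N\ge N_0$ and all inner blocks $b$.

(b) Almost surely there are infinite-volume Gibbs states $\mu^\pm$ with $\lim_N\mu^\pm(\bar c_{\Lambda_N})=\pm m_*$, where $m_*\ge1-\xi$.

(c) Almost surely every infinite-volume Gibbs state $\mu$ satisfies $\limsup_N|\Lambda_N|^{-1}\sum_{x\in\Lambda_N}\mu(s_x^2)\le\xi$.

This settles $d\ge4$ and covers the $\pm1$ fields of [1] without the Kac approximation. It lowers the threshold from $\varepsilon^{-2+o(1)}$ to a constant when $d=3$, and to a logarithm when $d=2$.

For $d\ge3$ a constant threshold is necessary, by high-temperature uniqueness. For $d=2$ the logarithm is necessary, by the following standard estimate.

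**Proposition 2.** Let $d=2$, $\varepsilon<1$ and $n=\lfloor\varepsilon^{-1/4}\rfloor$. Then
$$\mathbb E\sup_\mu|\mu(\sigma_0)|\le\varepsilon^{c/(1+\beta)}+C\beta\sqrt\varepsilon,$$
where the supremum is over Gibbs measures in volumes containing $\Lambda_n$. In particular, the magnetization tends to $0$ if $\varepsilon\to0$ and $\beta/G\to0$.

*Proof.* Condition on the spins outside $\Lambda_n$. Removing the field changes the mean of $\sigma_0$ by at most $2\beta\sum_{\Lambda_n}|h_x|$. In zero field, use the McBryan–Spencer shift [9], $\theta_x\mapsto\theta_x+it\log\frac{n+1}{|x|_\infty+1}$ with $0<t\le1$. It bounds the modulus of the mean by $(n+1)^{-t+C\beta t^2}$. Take $t=c/(1+\beta)$. ∎

Whether a *small* magnetization survives in $d=2$ at $\varepsilon$-independent temperature, as [11] suggests, is not decided here. Unlike [2, 3], we do not give a rate in $\varepsilon$ for the density of exceptional blocks.

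**Method.** The guiding picture comes from [2, 3]: the field acts like an anisotropy $\lambda\sum c_x^2$. We establish this for free energies rather than for ground-state energies. Lemma 5 compares local laws in an arbitrary surrounding field with the pure model on a torus, at a cost of order $\beta L^{d-2}$ rather than $\beta L^{d-1}$. This makes Gaussian domination available. A convexity argument then replaces the field by the anisotropy, which correlation inequalities can handle.

## 2. Notation and known inequalities

For a constant $K\ge1$, fixed in Section 5, let $L$ be the power of $2$ with $K\le\varepsilon L\sqrt G<2K$. Put
$$V=L^d,\qquad\mathcal E=\beta L^{d-2},\qquad\lambda=\tfrac12\beta\varepsilon^2G,\qquad\text{so that}\quad\tfrac12K^2\mathcal E\le\lambda V\le2K^2\mathcal E .$$
All asymptotics, and the word "eventually", refer to the limit $\varepsilon\to0$, $\beta/G\to\infty$. They are uniform in $N$ and in the number $k$ of boxes considered. In this limit $\mathcal E\to\infty$, $\log L\sim\log(1/\varepsilon)$ and $\varepsilon^2L^{4-d}\le C/\log L$. Constants $C$ may depend on $d$, on the law of $\alpha_0$ and, except in Sections 3 and 5, on $K$. Unmarked norms are $\ell^2$ norms.

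Let $\rho$ be the zero-field XY measure on the torus $\mathbb T$ of side $8L$. We use the FKG inequality, the standard properties of the FK representation of the Ising model [12], and the following facts.

**(F1)** (Griffiths, Ginibre [6].) In a ferromagnetic Ising model with nonnegative fields, $\langle\tau_X\rangle\ge0$ and $\langle\tau_X;\tau_Y\rangle\ge0$. With couplings and fields of arbitrary signs, $|\langle\tau_X\rangle|$ is at most its value when all of them are replaced by their absolute values.

**(F2)** (Messager, Miracle-Solé, Pfister [7].) In the zero-field XY model on a finite set, for any integers $n_x$, the expectation of $\cos(\sum n_x\theta_x)$ is maximized over boundary conditions by $\sigma\equiv e_1$.

**(F3)** (Gaussian domination [8].) For every $\mathbb R^2$-valued function $F$ on the edges of $\mathbb T$,
$$\rho\big(e^{\beta\sum_eF_e\cdot\nabla_e\sigma}\big)\le e^{\beta\|F\|^2/2}.$$

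**(F4)** Let $\varphi$ be the two-component Gaussian free field on $\mathbb T$, with weight $e^{-\|\nabla\varphi\|^2/2}$. Let $\mathcal N$ be a seminorm with $\mathcal N(v)\le r\|\nabla v\|$. For $t\ge1$, with $\rho$-probability at least $1-2e^{-t}$,
$$\beta\,\mathcal N(\sigma)^2\le C\big((E\,\mathcal N(\varphi))^2+r^2t\big).$$

Fact (F4) is the tail form of Talagrand's subgaussian comparison theorem [10, §§8.5–8.6]. It applies because $\mathcal N(v)$ is a supremum of $\langle F,\nabla v\rangle$ over gradient fields with $\|F\|\le r$. By (F3), the process $\sqrt\beta\langle F,\nabla\sigma\rangle$ is subgaussian for the metric of $\langle F,\nabla\varphi\rangle$.

## 3. Comparison with the torus

Write $c_x=\tau_xa_x$ and $s_x=\tau'_xa'_x$, where $a_x=|c_x|$, $a'_x=\sqrt{1-a_x^2}$ and $\tau_x,\tau_x'=\pm1$.

A probability measure on a finite graph is *admissible* if it is proportional to
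$$\exp\Big(\beta\sum\sigma_x\cdot\sigma_y+\beta\sum h_xs_x\Big)\prod_xP_x(da_x),$$
with counting measure on the signs. Here the real numbers $h_x$ and the laws $P_x$ are arbitrary. Some $\tau_x$ may be frozen to $+1$, and some $\tau'_x$ may be frozen to either value.

A site is *unbiased* if $h_x=0$ and $\tau'_x$ is free. It is *pure* if, in addition, $\tau_x$ is free and $\sigma_x$ is a priori uniform.

Both $\mu_N$ and $\rho$ are admissible. Admissibility is preserved by conditioning on values of $s_x$, or on positive values of $c_x$. Given $a$, the signs $\tau$ form a ferromagnetic Ising model with couplings $\beta a_xa_y$.

For a set $D$ of unbiased sites, let $\mu_D^\uparrow$ and $\mu_D^\to$ be the measures in $D$ with the single-site data of $\mu$ and boundary conditions $e_2$ and $e_1$ respectively. The next lemma adapts the FKG property found by Chayes [4]; see also [5].

**Lemma 3.** Under $\mu^\uparrow_D$ the amplitudes $a_D$ are positively associated. Moreover, $\mu(F)\ge\mu_D^\uparrow(F)$ for every increasing function $F(a_D)$.

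*Proof.* Under $\mu_D^\uparrow$, the density of $a_D$ with respect to $\prod P_x$ is proportional to $Z_0(a)Z'_0(a')$. These are Ising partition functions with free and plus boundary conditions. By (F1), their logarithms have nonnegative mixed second derivatives in $a$ and $a'$ respectively. Reversing the order in every coordinate preserves this property. Hence the FKG lattice condition holds in $a$.

Now condition $\mu$ on $(a,\tau')$ outside $D$. The density of $a_D$ is again proportional to a product $Z(a)Z'(a')$. By (F1), $Z/Z_0$ is increasing in $a_D$ and $Z'/Z_0'$ is decreasing in $a'_D$. So the ratio of the two densities is increasing in $a_D$, and FKG applies. ∎

**Lemma 4.** Let $\mu$ be admissible on a graph of degree at most $2d$. Let $A$ consist of pure sites, and let $S\subset A$ have distance at least $w$ from $A^c$. Let $\pi(\mu)$ be the density of $\sigma_S$ at the configuration $\sigma_S\equiv e_1$. Then
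$$e^{-C\beta|A|/w^2}\,\pi(\mu_A^\to)\le\pi(\mu)\le\pi(\mu_A^\to).$$

*Proof.* The density is continuous. So $\pi(\mu)$ is the limit as $t\to\infty$ of $\mu(e^{t\sum_Sc_x})$, divided by a normalization independent of $\mu$. The exponential is a nonnegative combination of functions $\cos(\sum n_x\theta_x)$. Thus (F2) gives the upper bound.

By (F1), the conditional mean of $e^{t\sum_Sc_x}$ given $a$ is at least its value in the free Ising model on $A$. That value is increasing in $a_A$. Lemma 3 therefore gives $\pi(\mu)\ge\pi(\mu_A^\uparrow)$.

Let $f=\frac\pi2\min(1,\operatorname{dist}(\cdot,S)/w)$. The partition functions of $\mu_A^\uparrow$ and $\mu_A^\to$ are equal, so the shift $\theta\mapsto\theta+f$ gives
$$\frac{\pi(\mu_A^\uparrow)}{\pi(\mu_A^\to)}=\mu^\to_{A\setminus S}\Big(e^{\beta\sum_e[\cos(\nabla\theta+\nabla f)-\cos\nabla\theta]}\Big)\ge e^{-\beta\|\nabla f\|^2/2}.$$
The inequality uses Jensen and the symmetry $\theta\mapsto-\theta$. ∎

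**Lemma 5.** Fix $\delta>0$, with $\delta L\ge10$. For $1\le i\le k$, let $I_i\subset B_i$ be lattice cubes of side at most $5L$ with $\operatorname{dist}(I_i,B_i^c)\ge\delta L$. Suppose the $B_i$ are disjoint, nonadjacent and pure for an admissible $\mu$. Let $F_i\ge0$ be either all functions of $s_{I_i}$, or all functions of $c_{I_i}$. Then
$$\mu\Big(\prod_iF_i\Big)\le e^{C_\delta k\mathcal E}\prod_i\rho(F_i).$$
For functions of $s$, the reverse inequality also holds, with $e^{-C_\delta k\mathcal E}$.

*Proof.* Let $I=\bigcup I_i$, $B=\bigcup B_i$ and $A=B\setminus I$. Let $S$ be the union of the outer boundaries of cubes halfway between $I_i$ and $B_i$. Let $\mu_*$ be the XY measure inside $S$ with boundary condition $e_1$.

For $F=F(s_I)\ge0$, compute the density of $\sigma_S$ at $e_1$ under $F\,d\mu$ in two ways:
$$\mu\big(F\,\pi(\mu(\cdot\mid s_I))\big)=\pi(\mu)\,\mu_*(F).$$
Lemma 4 applies both to $\mu$ and to $\mu(\cdot\mid s_I)$. Hence
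$$e^{-C_\delta k\mathcal E}\mu_*(F)\le\mu(F)\le e^{C_\delta k\mathcal E}\mu_*(F).\tag{1}$$
This also applies to $k$ independent tori in place of $\mu$, which proves both claims about $s$. The same proof gives (1) for functions of $c_I$ supported on $\{c_I>0\}$.

To allow arbitrary signs, let $p$ and $p^\uparrow$ be the densities of $c_I$ under $\mu$ and $\mu_B^\uparrow$. Fix a value $c$. In the Ising model given $a$, let $R(a)$ be the probability that $\tau_I=\operatorname{sgn}c$, divided by the probability that $\tau_I\equiv1$.

By (F1), $R$ is decreasing in every coupling. So $R\le R_B$, the same ratio for the free Ising model on $B$, and $R_B$ is decreasing in $a_B$. Apply Lemma 3 with $D=B$ to $\mu(\cdot\mid c_I=|c|)$:
$$\frac{p(c)}{p(|c|)}=\mu\big(R\mid c_I=|c|\big)\le\mu_B^\uparrow\big(R_B\mid c_I=|c|\big)=\frac{p^\uparrow(c)}{p^\uparrow(|c|)}.$$
By (1) for $\mu$ and for $\mu_B^\uparrow$, we have $p(|c|)\le e^{C_\delta k\mathcal E}p^\uparrow(|c|)$. Thus $p\le e^{C_\delta k\mathcal E}p^\uparrow$.

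Finally, exchanging the two spin components maps $\mu_B^\uparrow$ to $\mu_B^\to$ and preserves $\rho$. The claim for $s$ completes the proof. ∎

## 4. Estimates on the torus

Choose a power of two $m\to\infty$ with $m\le\log\log\min(1/\varepsilon,\beta/G)$. Put $\ell=L/m$ and $M=\log m$. Then $G/\beta\le m^{-2}$, and $m^{d+1}$ is both $o(\log L)$ and $o(\mathcal E)$.

Fix a negative power of two $\delta$. To each block attach the concentric cubes
$$J\subset I\subset B\qquad\text{of sides}\quad3L,\quad(5-2\delta)L,\quad5L.$$
Tile $I$ by *cells* $Q$ of side $\ell$, regard $B$ as a subset of $\mathbb T$, and set
$$Y=\beta\sum_Ih_xs_x,\qquad W=\lambda\sum_Ic_x^2 .$$

On each cell, define the Neumann potential $g^N$ of $h$ by
$$\sum_Qhv=\sum_{e\subset Q}\nabla g^N\nabla v+\bar v_Q\sum_Qh\qquad\text{for all }v.\tag{2}$$
The Dirichlet potential $g^D$ vanishes on the inner boundary of $Q$. It satisfies $\sum_Qhv=\sum_{e\subset Q}\nabla g^D\nabla v$ for all $v$ vanishing there.

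**Lemma 6.** With probability tending to one, for $g=g^N$ and $g=g^D$, and uniformly over cells,
$$\begin{gathered}\|\nabla g\|_Q^2=(1+o(1))\varepsilon^2G|Q|,\qquad\sum_Q\|\nabla g\|_{4,Q}^4\le MVL^{-4},\\ \|g^D\|_\infty=o(1),\qquad\beta\sum_Q\Big|\sum_Qh\Big|=o(\mathcal E).\end{gathered}\tag{3}$$
The error bounds are deterministic.

*Proof.* Let $\gamma_j$ be the nonzero eigenvalues of the relevant Laplacian on $Q$. Its normalized eigenfunctions $\chi_j$ are products of sines or cosines, so $|\chi_j|^2\le C/|Q|$ and $|\nabla\chi_j|^2\le C\gamma_j/|Q|$. The explicit eigenvalues give
$$|Q|^{-1}\sum_j\gamma_j^{-1}=(1+o(1))G,\qquad|Q|^{-1}\sum_j\gamma_j^{-2}\le C\ell^2G/\log L .$$
Indeed, the second quantity is $O(\ell^2)$ for $d=2$ and $O(\ell)$ for $d\ge3$.

The quadratic form $\|\nabla g\|_Q^2=\varepsilon^2\sum_j\langle\alpha,\chi_j\rangle^2/\gamma_j$ has the asserted mean. Its variance is at most $C\varepsilon^4\sum\gamma_j^{-2}$, so its relative variance is at most $C/\log L$. Chebyshev's inequality and a union bound over $O(m^d)$ cells give the first claim.

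Each $\nabla_eg$ is subgaussian with variance at most $C\varepsilon^2G\le CL^{-2}$. Markov's inequality gives the second claim. Each $g^D_x$ is subgaussian with variance at most $C/(m^2\log L)$. A union bound gives the third. The last expression in (3) has mean at most $C\mathcal E(m^d\varepsilon^2L^{4-d})^{1/2}=o(\mathcal E)$. ∎

Let $v^{[j]}_x$ be the average of $v$ over $x+[0,j)^d$. Put
$$r=\lceil1/(M\sqrt\lambda)\rceil\le L,\qquad w=\sigma-\sigma^{[r]}.$$

**Lemma 7.** There is an event $\mathcal R$, independent of $h$, with $\rho(\mathcal R^c)\le Ce^{-M\mathcal E}$, on which
$$\sum_Q\|\sigma-\bar\sigma_Q\|_Q^2+\|\sigma-\sigma^{[\ell]}\|^2\le CMV/m^2,\tag{4}$$
$$\|\nabla\sigma^{[r]}\|^2\le CM^2L^{d-2},\tag{5}$$
$$\max_{|S|\le\gamma|\mathbb T|}\|w\|_S^2\le C(\sqrt\gamma+1/M)\,GV/\beta\qquad\text{for }\gamma\in\{1,m^{-1/3}\}.\tag{6}$$

*Proof.* Apply (F4) with $t=M\mathcal E$. We use Poincaré's inequality in cells and the elementary bounds
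$$\begin{gathered}\|v-v^{[j]}\|\le d(j-1)\|\nabla v\|,\qquad\|\nabla v^{[j]}\|\le\|\nabla v\|,\\ E|\varphi_x-\varphi_y|^2\le CG,\qquad E\|\nabla\varphi^{[j]}\|^2\le2|\mathbb T|j^{-d}.\end{gathered}$$
The last one is Parseval's identity.

For (4), the resulting bound is $C(GV+\ell^2M\mathcal E)/\beta$. For (5) it is $C(Vr^{-d}+M\mathcal E)/\beta$, and $r^{-d}\le r^{-2}\le M^2\lambda$.

For (6), estimate the Gaussian mean using $\|v\|_S\le|S|^{1/4}\|v\|_4$. This gives $C(\sqrt\gamma\,GV+(r-1)^2M\mathcal E)/\beta$, and $(r-1)^2\le1/(M^2\lambda)$. ∎

The next estimate sharpens Gaussian domination by the direction-dependent factor $c_x^2$.

**Proposition 8.** For each fixed $t\in\mathbb R$, with probability tending to one,
$$\rho\big(e^{tY-t^2W}\big)\le e^{\mathcal E}.\tag{7}$$

*Proof.* We work on the event (3), except in the disorder average below. By (2) and (F3), $\rho(e^{2tY})\le e^{C_t\mathcal E}$. By Cauchy–Schwarz, $\mathcal R^c$ therefore contributes $o(1)$ to (7).

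Let $n=(\cos\psi,\sin\psi)$ range over fields that are constant on each cell, with $\psi\in\frac{2\pi}m\mathbb Z$. There are $e^{o(\mathcal E)}$ such fields. The events
$$\mathcal R_n=\mathcal R\cap\{\|\sigma-n\|_I^2\le V/m\}$$
cover $\mathcal R$. To see this, use (4) and round, in each cell, the spin closest to $\bar\sigma_Q$.

Fix $n$, and put $n^\perp=(-\sin\psi,\cos\psi)$, $v=\sigma-n$, $\tilde v=\sigma^{[r]}-n$ and $z=w\cdot(v+\tilde v)$. Then
$$s=\cos\psi\;\sigma\cdot n^\perp+\sin\psi\,\big(1-\tfrac12|\tilde v|^2\big)-\tfrac12z\sin\psi .$$
Write $Y=Y_1+Y_2+Y_3$ accordingly. On $\mathcal R_n$ we have $\|\tilde v\|_I^2\le CV/m$. We also have $W=W_n+o(\mathcal E)$, where $W_n=\lambda\sum_I\cos^2\psi$.

*The term $Y_1$.* By (2), (3) and (F3), for each fixed $t'$,
$$\rho(e^{t'Y_1})\le e^{t'^2W_n+o(\mathcal E)}.$$

*The term $Y_2$.* For an edge $xy$ in a cell, $\big|\nabla|\tilde v|^2\big|\le(|\tilde v_x|+|\tilde v_y|)|\nabla\sigma^{[r]}|$. On $\mathcal R_n$, (2), (3) and (5) give
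$$|Y_2|\le C\beta\|\nabla g^N\|_4\|\tilde v\|_4\|\nabla\sigma^{[r]}\|+o(\mathcal E)\le CM^{5/4}m^{-1/4}\mathcal E+o(\mathcal E)=o(\mathcal E).$$

*The term $Y_3$.* On $\mathcal R_n$, the set $S=\{x\in I:|v_x|+|\tilde v_x|>m^{-1/4}\}$ has size at most $CVm^{-1/2}$. By (6),
$$\|z\|^2\le m^{-1/2}\|w\|^2+16\|w\|_S^2=o(GV/\beta).$$
Neither $z$ nor $\mathcal R_n$ depends on $h$. Averaging over all of the disorder gives, for fixed $q$,
$$\mathbb E\sum_n\rho(e^{qtY_3};\mathcal R_n)\le e^{o(\mathcal E)}\exp\big(\beta^2\varepsilon^2\,o(GV/\beta)\big)=e^{o(\mathcal E)}.$$
So, with probability tending to one, every summand is at most $e^{\mathcal E/4}$.

Hölder's inequality with conjugate exponents $q',q$ now yields
$$\rho(e^{tY-t^2W};\mathcal R_n)\le\exp\big((q'-1)t^2W_n+\mathcal E/4+o(\mathcal E)\big).$$
Since $W_n\le C\mathcal E$, we can fix $q$ so that the first term is at most $\mathcal E/4$. Sum over $n$. ∎

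The *profile* $\kappa$ of a configuration assigns to each cell a point $\kappa_Q\in m^{-1}\mathbb Z\cap[-1,1]$ nearest to $\bar c_Q$, with a fixed rule for ties. There are $e^{o(\mathcal E)}$ profiles. Define
$$u_\kappa=\kappa_Qg^D\ \text{ on }Q,\qquad u_\kappa=0\ \text{ off }I,\qquad A_\kappa=\beta\|\nabla u_\kappa\|^2 .$$
Call $Z\ge0$ *negligible* if $\rho(e^{qZ})\le e^{o(\mathcal E)}$ for every fixed $q$, uniformly over fields satisfying (3). Finite sums of negligible functions are negligible.

**Lemma 9.** Assume (3) and fix $p$. There are negligible functions $Z^s(s_I)$ and $Z^c(c_I)$ such that, if $\theta$ has profile $\kappa$ and $t\in\{0,\pm1,\pm(p-1)\}$, then
$$|Y(\theta+tu_\kappa)-Y(\theta)-tA_\kappa|+|W(\theta+tu_\kappa)-A_\kappa/2|\le Z^s(\theta)+Z^c(\theta).\tag{8}$$

*Proof.* Write $u=u_\kappa$ and $g=g^D$. The increment of $Y$ is the sum of two terms $\beta\sum hfv$, with $(f,v)=(\cos tu-1,s)$ and $(f,v)=(\sin tu,c)$. In both cases $f$ vanishes on the inner boundaries of the cells. Hence
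$$\beta\sum hfv=\beta\sum_ef_e\nabla g\nabla v+\beta\sum_ev_e\nabla g\nabla f,$$
where $f_e$ and $v_e$ are averages over the endpoints of $e$.

Since $\|f\|_\infty=o(1)$, we have $\beta\|f_e\nabla g\|^2=o(\mathcal E)$. By (F3), the absolute value of the first sum, maximized over all $(\kappa,t)$, is a negligible function of $v_I$.

For $v=s$, the second sum is $o(\mathcal E)$. For $v=c$, it equals $t\beta\sum_e\kappa c_e|\nabla g|^2+o(\mathcal E)$. This differs from $tA_\kappa$ by at most $C|t|\beta\|\nabla g\|_4^2\|c-\kappa\|_I+o(\mathcal E)$.

Also $A_\kappa/2=\lambda\sum_I\kappa^2+o(\mathcal E)$ and $W(\theta+tu)=W(\theta)+o(\mathcal E)$. So all remaining errors are bounded by
$$C_p\sqrt M\,\mathcal E\,\|c-\kappa\|_I/\sqrt V+o(\mathcal E).$$
This function of $c_I$ is $o(\mathcal E)$ on $\mathcal R$, by (4), and $O(\sqrt M\mathcal E)$ everywhere. It is negligible because $\rho(\mathcal R^c)\le Ce^{-M\mathcal E}$. ∎

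## 5. The anisotropic model

Fix $\zeta\in(0,3^{-d})$. Call a block *bad* if $|\bar c_J|\le1-\zeta$, and *good* otherwise.

In Sections 5–7 we consider $k$ inner blocks whose cubes $B_i$ are disjoint and nonadjacent. The symbols $Y,W,u_\kappa,A_\kappa,Z^s,Z^c$ now denote sums over these boxes. Let $\nu$ be $\mu_N$ with the field removed on $\bigcup B_i$, and let $\nu_W\propto e^W\nu$. Put
$$\mathcal D=\{\text{all }k\text{ blocks are bad}\},\qquad\mathcal D'=\{|\bar c_{J_i}|\le1-\zeta/2\text{ for all }i\}.$$

**Proposition 10.** There is $K=K(d,\zeta)$ such that eventually $\nu_W(\mathcal D')\le e^{-2k\mathcal E}$, whatever the field outside $\bigcup B_i$.

*Proof. Reduction to one box.* Given $a$, use the FK representation of $\tau$. Let $\mathcal C_i$ be the largest value of $|J_i|^{-1}\sum_{x\in C\cap J_i}a_x$ over clusters $C$ formed by the open edges inside $B_i$. Since $|\bar c_{J_i}|\ge2\mathcal C_i-1$, the event $\mathcal D'$ forces $\mathcal C_i\le1-\zeta/4$ for all $i$.

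Let $F_i(a)$ be the probability of $\{\mathcal C_i\le1-\zeta/4\}$ under the free FK measure on $B_i$. It is decreasing in $a$. Comparison of FK boundary conditions and Lemma 3 give
$$\nu_W(\mathcal D')\le\nu_W\Big(\prod_iF_i\Big)\le\prod_i(\nu_W)^\uparrow_{B_i}(F_i).$$
By positive association, removing the anisotropy from $I_i\setminus J_i$ increases each factor.

Under the boundary condition $e_2$, clusters receive independent fair signs. The conditional mean of $\bar c_J^{\,2}$ is then at most $\mathcal C$. By Markov's inequality, $F(a)\le(8/\zeta)P(\bar c_J^{\,2}\le1-\zeta/8\mid a)$.

Apply Lemma 5 to $J\subset B$, treating the numerator as a function of $c$ and the denominator as a function of $s$. Each factor is at most
$$\frac8\zeta\,e^{C_0\mathcal E}\;\frac{\rho\big(e^{-\lambda\|s\|_J^2};\ \bar c_J^{\,2}\le1-\zeta/8\big)}{\rho\big(e^{-\lambda\|s\|_J^2}\big)},\qquad C_0=C_0(d).\tag{9}$$

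*The denominator.* Fix $x_0\in J$. By (F3) and Markov's inequality, $\|\sigma-\sigma_{x_0}\|_J^2\le CGV/\beta$ with probability at least $1/2$. This event is rotation invariant, so it is independent of the uniform spin $\sigma_{x_0}$. Requiring also $|\theta_{x_0}|\le1/m$ shows that the denominator is at least $e^{-o(\mathcal E)}$.

*The numerator.* Let $M_0=C_0+3$ and $v=c^{[\ell]}$. By (4) and (F4), outside an event of probability $Ce^{-M_0\mathcal E}$,
$$\|c-v\|^2=o(V),\qquad\|\nabla v\|^2\le CM_0L^{d-2}.$$
Suppose in addition that $\|s\|_J^2\le\gamma V$, where $\gamma<1$. Then $\sum_J(1-v^2)\le(\gamma+o(1))V$. The function $\Phi(t)=(3t-t^3)/2$ satisfies
$$|\Phi(c)-c|\le s^2,\qquad|\nabla_{xy}\Phi(v)|\le C(1-v_x^2)|\nabla_{xy}v|+C|\nabla_{xy}v|^2 .$$
Apply the $\ell^1$ Poincaré inequality to $\Phi(v)$ on $J$, and then Cauchy–Schwarz. This gives
$$|J|^{-1}\sum_J|c-\bar c_J|\le C\sqrt{\gamma M_0}+o(1).$$
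Consequently
$$1-\bar c_J^{\,2}=|J|^{-1}\sum_J\big(s^2+(c-\bar c_J)^2\big)\le C\sqrt{\gamma M_0}+o(1).$$
Fix $\gamma$ so that the right side is eventually less than $\zeta/8$. The numerator of (9) is then at most $e^{-\lambda\gamma V}+Ce^{-M_0\mathcal E}$. Fix $K$ with $K^2\gamma/2\ge M_0$. Then (9) is at most $e^{-3\mathcal E+o(\mathcal E)}$. ∎

From now on $K$ is fixed.

## 6. Replacing the field by the anisotropy

Let $\mu'\propto e^Y\nu$. This is $\mu_N$ with the field removed only in the corridors $B_i\setminus I_i$.

**Proposition 11.** For each $\delta$ there is $p\ge2$ such that eventually the following holds. If each box satisfies (3), and satisfies (7) for $t\in\{2,p,1-p\}$, then $\mu'(\mathcal D)\le e^{-k\mathcal E/2}$.

*Proof.* Here $C$ may depend on $\delta$, but not on $p$. We have $0\le W,A_\kappa\le Ck\mathcal E$. Both $Y$ and $W$ are functions of $s$, so Lemma 5 gives
$$\nu(e^{tY-t^2W})\le e^{Ck\mathcal E},\qquad t\in\{2,p,1-p\}.\tag{10}$$

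Put $Z=Z^s+Z^c$. By Cauchy–Schwarz and Lemmas 5 and 9, eventually $\nu(e^{qZ})\le e^{Ck\mathcal E}$ for each fixed $q$, with $C$ independent of $q$. Take $q$ large in terms of $p$, and use (10) with $t=2$ and Cauchy–Schwarz. This gives
$$\nu\big(e^Y+e^W;\ Z>k\mathcal E/p^2\big)\le e^{-k\mathcal E}.\tag{11}$$
Let $\Omega_\kappa$ be the event that the profile is $\kappa$ and $Z\le k\mathcal E/p^2$. There are $e^{o(k\mathcal E)}$ profiles. Fix one, and write $u=u_\kappa$, $A=A_\kappa$.

*A convexity inequality.* Let $e^{-H}$ be the density of $\nu$. There is no field on the support of $u$, so $\partial_t^2H(\theta+tu)\le A$. Hence
$$(1-\tfrac1p)H(\theta\mp u)+\tfrac1pH(\theta\pm(p-1)u)\le H(\theta)+\tfrac{p-1}2A .$$
Suppose that on an event $\Omega$, for one choice of signs,
$$\Psi(\theta)+\tfrac{p-1}2A\le(1-\tfrac1p)\Psi_1(\theta\mp u)+\tfrac1p\Psi_2(\theta\pm(p-1)u)+Ck\mathcal E/p .\tag{12}$$
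Hölder's inequality and shift invariance of $d\theta$ then give
$$\nu(e^\Psi;\Omega)\le e^{Ck\mathcal E/p}\,\nu(e^{\Psi_1})^{1-1/p}\,\nu(e^{\Psi_2})^{1/p}.\tag{13}$$

*Upper bound.* Take $\Omega=\mathcal D\cap\Omega_\kappa$, the upper signs, and
$$\Psi=Y,\qquad\Psi_1=W+\log1_{\mathcal D'},\qquad\Psi_2=pY-p^2W .$$
If $\theta\in\mathcal D$, then $\theta-u\in\mathcal D'$ because $\|u\|_\infty=o(1)$. By (8), up to an error $O(k\mathcal E/p)$, the right side of (12) equals
$$\tfrac12A+Y+(p-1)A-\tfrac p2A=Y+\tfrac{p-1}2A .$$
So (12) holds. Sum (13) over $\kappa$, and use (10), (11), $\nu(e^W)\ge1$ and Proposition 10:
$$\nu(e^Y;\mathcal D)\le e^{Ck\mathcal E/p}\nu(e^W;\mathcal D')^{1-1/p}+e^{-k\mathcal E}\le2e^{Ck\mathcal E/p-k\mathcal E}\,\nu(e^W).$$

*Lower bound.* Take $\Omega=\Omega_\kappa$, the lower signs, and
$$\Psi=W,\qquad\Psi_1=Y,\qquad\Psi_2=(1-p)Y-(p-1)^2W .$$
The terms in $Y(\theta)$ cancel. Up to $O(k\mathcal E/p)$, the left side of (12) is $pA/2$, and the right side is
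$$(p-1)A-\frac{(p-1)^2}{2p}A=\frac p2A-\frac A{2p}.$$
So (12) holds again. Summing over $\kappa$ gives $\frac12\nu(e^W)\le e^{Ck\mathcal E/p}\nu(e^Y)^{1-1/p}$. Since $\nu(e^W)\ge1$, this implies $\nu(e^Y)\ge e^{-Ck\mathcal E/p}\nu(e^W)$.

Dividing the two bounds, $\mu'(\mathcal D)\le2e^{(C/p-1)k\mathcal E}$. Take $p$ large. ∎

## 7. The corridors

For a function $f$ on a block $b$, with Neumann potential $g$ in $b$, put
$$\mathcal Q_b(f)=\beta\|\nabla g\|^2+\beta\Big|\sum_bf\Big| .$$
Let $U_0$ be the set of blocks contained in $\bigcup B_i$. Let $U_n$ be its $n$-neighbourhood in the sup metric on blocks. Then $|U_n|\le(2n+5)^dk$, and the blocks of $U_{L+1}$ lie in $\Lambda_N$. Define
$$\Xi=\sum_{n=1}^L2^{-n}\sum_{b\in U_n}\big(\mathcal E+\mathcal Q_b(h)\big)+2^{-L}\beta\sum_{b\in U_{L+1}}\sum_{x\in b}|h_x| .$$
Let $h'$ be the restriction of $h$ to the corridors, and let $X=\beta\sum h'_xs_x$.

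**Lemma 12.** For every field and every $t\ge1$, with $C$ independent of $\delta$,
$$\log\mu_N(e^{|X|})\le C\Big(\Xi/t+t\sum_{b\in U_0}\mathcal Q_b(h')\Big).$$

*Proof.* Let $\mu^0=\mu_N$. For $n\ge1$, let $\mu^n$ be $\mu_N$ with the field removed on $U_n$. Put $T_n(f)=\beta\sum_{b\in U_n}|\sum_bfs|$ and $y_n=\log\mu^n(e^{2T_n(h)})$.

Split $U_n$ into $4^d$ classes according to block coordinates modulo $4$. Apply Hölder's inequality over the classes, Lemma 5 to each class, and then (F3). For $0\le n\le L$ and $t\ge1$ this gives
$$\log\mu^{n+1}(e^{tT_n(f)})\le C\sum_{b\in U_n}\big(\mathcal E+t^2\mathcal Q_b(f)\big).\tag{14}$$

The measure $\mu^n$ is a tilt of $\mu^{n+1}$ by an exponent bounded in absolute value by $T_{n+1}(h)$. So Cauchy–Schwarz and Jensen give, for $F\ge0$,
$$\mu^n(F)\le\mu^{n+1}(F^2)^{1/2}e^{y_{n+1}}.\tag{15}$$
Consequently, for $1\le n\le L$,
$$y_n\le\tfrac12\log\mu^n(e^{4T_n(h)})\le C\sum_{b\in U_n}\big(\mathcal E+\mathcal Q_b(h)\big)+\tfrac12y_{n+1}.$$
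Iterate, and bound $y_{L+1}$ using $|s_x|\le1$. This gives $y_1\le C\Xi$.

Finally, $\log\mu_N(e^{|X|})\le t^{-1}\log\mu^0(e^{tT_0(h')})$. Apply (15) and (14) with $n=0$. ∎

**Lemma 13.** There is $C_1$, independent of $\delta$, with the following properties. For a single box, with probability tending to one,
$$\sum_{b\subset B}\mathcal Q_b(h')\le C_1\delta\mathcal E.\tag{16}$$
For each fixed $j\ge1$, eventually $\mathbb P(\Xi>C_1k\mathcal E)\le2e^{-jk}$.

*Proof.* Let $S\subset b$. The first term of $\mathcal Q_b(h1_S)/\mathcal E$ is a nonnegative quadratic form $\langle\alpha,\Gamma\alpha\rangle$. As in Lemma 6, the eigenfunction expansion gives
$$\operatorname{Tr}\Gamma\le C\varepsilon^2L^{2-d}G|S|\le C|S|/V,\qquad\|\Gamma\|\le C\varepsilon^2L^{4-d}=o(1).$$
Linearizing with an auxiliary Gaussian vector and using subgaussianity gives $\mathbb Ee^{j\langle\alpha,\Gamma\alpha\rangle}\le e^{Cj\operatorname{Tr}\Gamma}$ once $j\|\Gamma\|$ is small. The second term is the absolute value of a subgaussian sum of variance $o(1)$. By Cauchy–Schwarz,
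$$\mathbb E\exp\big(j\mathcal Q_b(h1_S)/\mathcal E\big)\le\exp\big(Cj|S|/V+o(1)\big).$$

A corridor has at most $C\delta V$ sites, and $j$ is arbitrary. So (16) follows from Chernoff's bound.

In $\Xi$, the independent variables $\mathcal Q_b(h)$ carry weights in $[0,1]$ whose sum is at most $Ck$. By Jensen, their weighted sum has exponential moment at most $e^{Cjk}$ at parameter $j/\mathcal E$. The last term of $\Xi$ involves at most $CkL^{2d}$ sites, so its corresponding moment is $e^{o(k)}$. Apply Chernoff's bound to both terms. ∎

## 8. Proof of Theorem 1

Let $\mathbf P$ be the joint law of the disorder and of the spins under $\mu_N$.

**Proposition 14.** For every $\eta>0$, eventually every set $U$ of inner blocks satisfies
$$\mathbf P(\text{all blocks of }U\text{ are bad})\le\eta^{|U|}.$$

*Proof.* Consider a family of $k$ boxes that satisfy (16) and have $\Xi\le2C_1k\mathcal E$. Lemma 12 with $t=\delta^{-1/2}$ gives $\log\mu_N(e^{|X|})\le C\sqrt\delta\,k\mathcal E$. Fix $\delta$ so that $C\sqrt\delta\le1/8$. Then fix $p$ as in Proposition 11.

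Call a box *typical* if it satisfies (3), (16), and (7) for $t\in\{2,p,1-p\}$. This depends only on the field in $B$, and has probability $1-o(1)$. If all boxes of the family are typical, Cauchy–Schwarz gives
$$\mu_N(\mathcal D)\le\mu_N(e^{-X};\mathcal D)^{1/2}\mu_N(e^X)^{1/2}\le\mu'(\mathcal D)^{1/2}\mu_N(e^{|X|})\le e^{-k\mathcal E/8}.\tag{17}$$

Given $U$, choose $k\ge6^{-d}|U|$ of its blocks with coordinates congruent modulo $6$. Their boxes are disjoint and nonadjacent. Outside a disorder event of probability $2^ko(1)^{k/2}+2e^{-jk}$, at least half of them are typical and $\Xi\le C_1k\mathcal E$.

Passing to a subfamily decreases $\Xi$. So the deterministic estimate (17) applies to the typical subfamily. The required probability is at most
$$2^ko(1)^{k/2}+2e^{-jk}+e^{-k\mathcal E/16}.$$
Take $j$ large. ∎

Now choose $\zeta$ and $\eta$ sufficiently small in terms of $\xi$ and $d$. Choose $\varepsilon_0,\beta_0$ so that Proposition 14 applies, and fix $\varepsilon$ and $\beta$.

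**Proof of (a).** If $b$ is good, every block $b'\subset J(b)$ satisfies $\operatorname{sgn}(\bar c_{J(b)})\,\bar c_{b'}\ge1-3^d\zeta>0$. Neighbouring good blocks therefore have the same sign.

The inner blocks form a cube. Suppose two of them, $b$ and $b'$, are not joined by a path of good inner blocks. Then some $*$-connected set of bad blocks meets every path between them in this cube [13]. Such a set, if it has $n$ elements, lies within block distance $Cn$ of $b$ or $b'$. There are at most $C^n$ candidates, so this event has probability at most $\sum_n(C\eta)^n$. Hence, for all inner $b,b'$,
$$\mathbb E\,\mu_N(\bar c_b\bar c_{b'})\ge1-\xi/2.\tag{18}$$

It remains to show that the boundary selects the sign. In the FK representation given $a$, with wired boundary $\partial$,
$$\mu_N(c_xc_y)\le\mu_N(c_x)+P(x\leftrightarrow y,\ x\not\leftrightarrow\partial).\tag{19}$$
Take $n$ inner blocks $b_i$ in the outermost layer along one face, with $n\to\infty$ as $N\to\infty$. Let $y_i\in b_i$ have the same position within their blocks. Join them to $\partial$ by vertex-disjoint straight paths $P_i$ of length at most $3L^2$.

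Let $E_i$ be the event that, without using the edges of $P_i$, the site $x$ is connected to a vertex of $P_i$ but not to $\partial$. It contains $\{x\leftrightarrow y_i,\ x\not\leftrightarrow\partial\}$.

The events $E_i\cap\{P_i\text{ open}\}$ are disjoint. Indeed, suppose the events for $i\ne j$ both occur. Follow an open path from $x$ until it first hits $P_i\cup P_j$, say in $P_i$. Continuing along $P_i$ reaches $\partial$ without using $P_j$, which contradicts $E_j$.

Given $a$ and all other edges, $P_i$ is open with probability at least $q_i=\prod_{yz\in P_i}\tanh(\beta a_ya_z)$. Thus $\sum_iq_iP(E_i\mid a)\le1$. For any $q>0$ it follows that
$$\frac1n\sum_i\mathbf P(E_i)\le\frac1{nq}+\max_i\mathbf P(q_i<q).$$
Each $\theta_y$ has density at most $e^{2\beta(2d+|h_y|)}$, which has finite mean. So the last term tends to $0$ as $q\to0$, uniformly in $N$. The left side therefore tends to $0$ as $N\to\infty$, uniformly in $x$.

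Average (19) over $x\in b$, over $i$, and over the position of $y_i$. Together with (18), this proves (a).

**Proof of (b).** Average $\mathbf P$ over translations by $\Lambda_N$, and take a subsequential weak limit. The limit is translation invariant and has the original disorder marginal. The Gibbs kernels are local and continuous in $(h,\sigma)$. Hence the conditional law $\mu^+$ of $\sigma$ given $h$ is almost surely a Gibbs state, and it is translation covariant.

By (a), $m_*=\mathbb E\mu^+(c_0)\ge1-\xi$. The ergodic theorem gives the asserted limit. Obtain $\mu^-$ by the reflection $c\mapsto-c$.

**Proof of (c).** Let $n\asymp N^d$ be the number of inner blocks. Let $\mathcal B_N$ be the event that at least $\xi n/2$ of them are bad. Then
$$\mathbf P(\mathcal B_N)\le2^n\eta^{\xi n/2}\le e^{-2n}.$$
By Markov's inequality and Borel–Cantelli, almost surely $\mu_N(\mathcal B_N)\le e^{-n}$ for all large $N$. Changing the boundary condition multiplies probabilities by at most $e^{C\beta N^{d-1}}$. Hence $\mu(\mathcal B_N)\to0$ for every Gibbs state $\mu$.

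On a good block the average of $s_x^2$ is at most $2\cdot3^d\zeta\le\xi/2$. The inner blocks cover all but a vanishing fraction of $\Lambda_N$. This proves (c). ∎
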